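# The D-affine flag varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the D-affine flag varieties over an algebraically closed field of characteristic $p>0$. They are the products of projective spaces, odd-dimensional quadrics, and flag varieties of groups of rank two. In particular, the answer does not depend on $p$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. For a smooth variety $X$, let $\mathcal D_X$ be Grothendieck's sheaf of differential operators. A *D-module* is an $\mathcal O_X$-quasi-coherent left $\mathcal D_X$-module. The variety is *D-affine* if every D-module is generated over $\mathcal D_X$ by its global sections and has no higher cohomology.

A *flag variety* is a quotient $G/P$, where $G$ is semisimple and simply connected and $P$ is a reduced parabolic subgroup. It is a product of flag varieties of simple groups, which we call its factors.

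In characteristic zero, flag varieties are D-affine by the Beilinson–Bernstein theorem [BB]. In characteristic $p$, their classification has been an open problem since Haastert's work [H]; see [Ru] and [R, §1.2]. The known results, surveyed in [R], are:

- $\mathbb P^n$ and $SL_3/B$ are D-affine (Haastert [H]).
- The quadric $Q_n$ is D-affine if $n$ is odd and $p\ge n$ (Langer [L1]).
- $Sp_4/B$ is D-affine if $p$ is odd (Samokhin [S]).
- $\mathrm{Gr}(2,5)$ is not D-affine (Kashiwara–Lauritzen [KL]).
- $Q_{2m}$ is not D-affine if $m\geq2$ and $p$ is odd (Rączka [R], 2026).

The other known cases follow from these by taking products and using that D-affinity descends along fibrations [L2].

Let $K$ be the adjoint variety of type $G_2$. It has dimension five, and the flag varieties of $G_2$ are $Q_5$, $K$ and $G_2/B$.

**Theorem.** *In every characteristic $p>0$, a flag variety is D-affine if and only if each of its factors is isomorphic to one of*
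$$\mathbb P^n,\qquad Q_{2m+1},\qquad K,\qquad SL_3/B,\qquad Sp_4/B,\qquad G_2/B .$$

The new positive cases are the odd quadrics $Q_n$ with $p<n$, the variety $Sp_4/B$ for $p=2$, and $K$ and $G_2/B$ for all $p$. The necessity is new for all flag varieties not covered by [KL] and [R]. In particular, the theorem settles the case of $\mathbb P(T_{\mathbb P^3})$, which is singled out as open in [R].

**Method.** Achinger [A] identifies the summands of Frobenius push-forwards on quadrics by applying the projection formula to test bundles. He then iterates inside a class of bundles stable under $F_*$. We use this idea in three ways.

1. Line bundle summands of $F^r_*\mathcal O$ give an obstruction to D-affinity (§3). We combine them with local cohomology modules, whose use in this problem goes back to [KL].
2. On an odd quadric, $F_*$ moves all twists of the spinor bundle towards a single twist. Hence self-extensions of $F^r_*\mathcal O$ die under further push-forward, even when they are nonzero (§4).
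3. On $K$, for $p\ne3$, we find an $F_*$-stable class with five indecomposable bundles (§5).

A general argument then handles full flag varieties (§6).

## 2. Preliminaries

Write $F$ for the absolute Frobenius and $\omega$ for the canonical bundle. A sheaf is *acyclic* if all its cohomology, including $H^0$, vanishes. The notation $E^\oplus$ means a finite direct sum of copies of $E$. Subbundles have locally free quotients.

We use these standard facts about flag varieties [BK, §§2.2, 3.1, 3.4].

- They are Frobenius split.
- Globally generated line bundles have no higher cohomology (Kempf vanishing).
- For two such line bundles, $H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ is surjective.
- Schubert varieties are Cohen–Macaulay.

A Schubert cell $C\subset X$ of codimension $c$ is cut out by $c$ equations in an affine open set. So for any affine variety $Y$ and quasi-coherent sheaf $\mathcal F$,
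$$H^i_{Y\times C}(Y\times X,\mathcal F)=0\qquad(i>c).\tag{1}$$

Every D-module on $G/B$ is generated by its global sections [H, 4.4.1]. The same follows on $G/P$, since pull-back to $G/B$ is faithfully exact and preserves global sections. Descending induction on $i$ now shows that a flag variety $X$ is D-affine if and only if $H^i(X,\mathcal D_X)=0$ for all $i>0$. By the Künneth formula, it suffices to prove the theorem for simple $G$.

For vector bundles $E,E'$, the sheaf of differential operators from $E$ to $E'$ is
$$E'\otimes\mathcal D_X\otimes E^\vee=\bigcup_r\mathcal Hom_{\mathcal O^{p^r}}(E,E');$$
see [H, §1.2]. Put
$$\mathsf h^i(E,E')=H^i(X,E'\otimes\mathcal D_X\otimes E^\vee)=\varinjlim_r\operatorname{Ext}^i(F^r_*E,F^r_*E').$$
The transition maps respect direct sum decompositions of $E$ and $E'$. Set $E^\dagger=E^\vee\otimes\omega$. Duality for $F$ gives a natural isomorphism $F_*(E^\dagger)\cong(F_*E)^\dagger$. Therefore
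$$\mathsf h^i(E,E')\cong\mathsf h^i(F_*E,F_*E'),\qquad \mathsf h^i(E,E')\cong \mathsf h^i(E'^\dagger,E^\dagger).\tag{2}$$

**Lemma 2.1.** *Let $X$ and $Y$ be flag varieties.*

(a) *If $X$ is D-affine and $E$ is a direct summand of $F^r_*\mathcal O_X$, then $H^{>0}(X,E\otimes M)=0$ for every D-module $M$.*

(b) *If $G/P$ is D-affine and $P\subset P'$, then $G/P'$ is D-affine.*

(c) *If $f:Y\to X$ is finite, surjective and purely inseparable, then $X$ is D-affine if and only if $Y$ is.*

*Proof.* Pull-backs of D-modules are D-modules. Part (a) follows from $H^i(F^{r*}M)=H^i(F^r_*\mathcal O\otimes M)$. Part (b) follows in the same way, because the projection $f:G/P\to G/P'$ satisfies $Rf_*\mathcal O=\mathcal O$.

In (c), there is a finite morphism of schemes $g:X\to Y$ such that $fg$ and $gf$ are powers of Frobenius. Since both varieties are Frobenius split, $\mathcal O_X$ is a summand of $f_*\mathcal O_Y$, and $\mathcal O_Y$ is a summand of $g_*\mathcal O_X$. Apply the projection formula again. ∎

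## 3. Necessity

### 3.1. An obstruction

**Proposition 3.1.** *Let $X$ be a D-affine flag variety. Let $L$ be a globally generated line bundle such that $\omega^{-1}\otimes L^{-1}$ is ample. If $Y\subset X$ is a closed Cohen–Macaulay subvariety of codimension $c\geq1$, then*
$$H^i_Y(X,L^{-1})=0\quad(i>c),\qquad H^i(X\setminus Y,L^{-1})=0\quad(i\ge c).$$

*Proof.* We first show that $L^{-1}$ is a summand of $F^r_*\mathcal O$ for large $q=p^r$. Adjunction and duality give
$$\operatorname{Hom}(L^{-1},F^r_*\mathcal O)=H^0(L^q),\qquad \operatorname{Hom}(F^r_*\mathcal O,L^{-1})=H^0(\omega^{1-q}\otimes L^{-q}).$$
The composite of the maps given by sections $s$ and $t$ is the scalar $\tau(st)$, where $\tau:H^0(\omega^{1-q})\to k$ is the Frobenius trace. We have $\tau\neq0$ because $X$ is Frobenius split. For large $q$ both line bundles are globally generated, so the products $st$ span $H^0(\omega^{1-q})$. Thus some $\tau(st)$ is nonzero, which gives the summand.

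In characteristic $p$, a Cohen–Macaulay subvariety $Y$ of codimension $c$ in a smooth variety has $\mathcal H^j_Y(\mathcal O)=0$ for $j\ne c$ [PS, III.4.1]. Hence
$$H^{c+i}_Y(X,L^{-1})=H^i(X,L^{-1}\otimes\mathcal H^c_Y(\mathcal O)).$$
Since $\mathcal H^c_Y(\mathcal O)$ is a D-module, this vanishes for $i>0$ by Lemma 2.1(a). The same lemma gives $H^{>0}(X,L^{-1})=0$, and the second assertion follows. ∎

### 3.2. Picard number one

Fix $T\subset B\subset P$, with the roots of $B$ positive. Assume that $P$ is maximal, corresponding to a fundamental weight $\varpi$ and a simple reflection $s$. Let $X=G/P$, and let $\mathcal O(1)$ be the ample generator of its Picard group.

Let $W^P$ be the set of minimal representatives of $W/W_P$. For $w\in W^P$, let $C_w=BwP/P$, with closure $X_w$ of dimension $\ell(w)$. Let $X^w$ be the opposite Schubert variety, of codimension $\ell(w)$. Recall that $X_w\cap X^v\neq\emptyset$ if and only if $v\le w$.

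**Lemma 3.2.** *If $X_w\ne X$ has codimension $c$, then $H^c_{X_w}(X,\mathcal O(-1))\ne0$.*

*Proof.* We compare $T$-weights, as in Kempf's Grothendieck–Cousin complex [Ke]. Let $\Phi_P$ be the set of roots of the unipotent radical of $P$. The standard affine chart at $uP$ has coordinates $x_\beta$ of weights $\beta\in u\Phi_P$. On this chart, $\mathcal O(-1)$ has a generator of weight $u\varpi$, and $C_u$ is defined by the $x_\beta$ with $\beta>0$.

So $H^*_{C_u}(X,\mathcal O(-1))$ is concentrated in degree $\operatorname{codim}C_u$. It has a basis of monomials with negative exponents for $\beta>0$ and nonnegative exponents for $\beta<0$. Its highest weight is
$$\mu_u=u\varpi-\sum_{\beta\in u\Phi_P,\ \beta>0}\beta=-\rho-\tilde u(\rho-\varpi),$$
where $\tilde u$ is the longest element of $uW_P$.

The weight $\rho-\varpi$ is dominant with stabilizer $\{1,s\}$. Thus $u<w$ implies $\mu_u\le\mu_w$, with equality only if $\tilde u=\tilde ws$. Every simple reflection other than $s$ is a right descent of $\tilde w$. Since $\tilde w\neq w_0$, we have $\tilde ws>\tilde w$. Hence $\mu_u<\mu_w$ for all $u<w$ in $W^P$.

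It follows that the weight $\mu_w$ does not occur in the last term of the exact sequence
$$H^c_{X_w}(X,\mathcal O(-1))\to H^c_{C_w}(X,\mathcal O(-1))\to H^{c+1}_{X_w\setminus C_w}(X,\mathcal O(-1)).$$
It occurs in the middle term, so it occurs in the first. ∎

**Proposition 3.3.** *If $X$ is D-affine, then $W^P$ has at most one element of each length.*

*Proof.* Suppose $v\ne v'$ have the same length. Among the elements $w\not\ge v$ of $W^P$, choose one of maximal length $d$. Then $d\geq\ell(v)\geq1$, and $X_w$ lies in $X^\circ=X\setminus X^v$.

The open set $X^\circ$ is a union of opposite cells of codimension at most $d$. By (1), quasi-coherent sheaves on $X^\circ$ have no cohomology above degree $d$. So for every closed subscheme $Y\subset X$ supported on $X_w$, the restriction
$$H^d(X^\circ,\omega_X(1))\to H^d(Y,\omega_X(1)|_Y)$$
is surjective. Its source vanishes by Proposition 3.1, applied to $X^v$ and $L=\omega_X^{-1}(-1)$.

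Serre duality gives $\operatorname{Ext}_X^{\dim X-d}(\mathcal O_Y,\mathcal O(-1))=0$. Taking the direct limit over $Y$ contradicts Lemma 3.2. ∎

**Corollary 3.4.** *If $G$ is simple and $X$ is D-affine, then the node of $\varpi$ is an end node of $A_n$, the first node of $B_n$ or $C_n$, or a node of a rank two diagram. Thus $X$ is a projective space, an odd quadric, or $K$.*

*Proof.* If $w\in W^P$ and $\langle w\varpi,\alpha_j^\vee\rangle>0$, then $s_jw\in W^P$ has length $\ell(w)+1$. By Proposition 3.3, each weight in $W\varpi$ therefore has at most one positive coordinate in the basis of fundamental weights.

Label the node of $\varpi$ by $1$ and walk along the diagram. As long as the edges between $1,\dots,j$ are simple, the weight $s_j\cdots s_1\varpi$ has coordinate $-1$ at $j$ and a positive coordinate at every neighbour of $j$ other than $j-1$. So there is at most one such neighbour, which we label $j+1$.

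If the edge from $j$ to $j+1$ is multiple, then $s_{j+1}s_j\cdots s_1\varpi$ has positive coordinates at $j$ and at every other neighbour of $j+1$. So there is no other neighbour. The diagram is thus a path starting at $1$ in which only the last edge can be multiple. ∎

### 3.3. Higher Picard number

**Proposition 3.5.** *For $n\geq3$, the incidence variety $X=\{\sum_{i=0}^nx_iy_i=0\}\subset\mathbb P^n\times\mathbb P^n$ is not D-affine.*

*Proof.* The bigraded ring $R=k[x,y]/(\sum x_iy_i)$ is Cohen–Macaulay of dimension $2n+1$. The ideal $\mathfrak a=(x_0,x_1,y_2,\dots,y_n)$ defines a subvariety $Y\cong\mathbb P^{n-2}\times\mathbb P^1$ of codimension $n$ in $X$.

Since $\mathfrak a$ has $n+1$ generators, the functor $H^{n+1}_{\mathfrak a}$ is right exact. Apply it to the quotient map $R\to k[x_0,x_1,y_2,\dots,y_n]$. The class of $(x_0x_1y_2\cdots y_n)^{-1}$ shows that $H^{n+1}_{\mathfrak a}(R)$ is nonzero in bidegree $(-2,1-n)$.

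Let $\mathfrak c=(x)\cap(y)$ be the irrelevant ideal. There is an exact sequence
$$H^{n+1}_{\mathfrak a+\mathfrak c}(R)\to H^{n+1}_{\mathfrak a}(R)\to\bigoplus_{a,b}H^{n+1}_Y(X,\mathcal O(a,b)).$$
The zero set of $\mathfrak a+\mathfrak c$ is a union of linear spaces of dimensions $2$ and $n-1$. It has codimension $n+2$, so the first term vanishes. Therefore $H^{n+1}_Y(X,\mathcal O(-2,1-n))\ne0$.

For $L=\mathcal O(2,n-1)$, the bundle $\omega^{-1}\otimes L^{-1}=\mathcal O(n-2,1)$ is ample. By Proposition 3.1, $X$ is not D-affine. ∎

Now let $G$ be simple, and let $G/P$ be D-affine of Picard number at least two. By Lemma 2.1(b), every maximal parabolic containing $P$ appears in Corollary 3.4. So either $G$ has rank two and $P=B$, or $G/P$ is an incidence variety of type $A_n$ with $n\geq 3$. Proposition 3.5 excludes the second case. This proves necessity in the theorem.

## 4. Odd quadrics

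**Proposition 4.1.** *For $n=2m+1\geq3$, the quadric $Q_n$ is D-affine for every $p$.*

*Proof.* Suppose $p=2$. Write the equation as $x_0^2+x_1x_2+\dots+x_nx_{n+1}=0$. Forgetting $x_0$ gives a finite purely inseparable map $Q_n\to\mathbb P^n$, so Lemma 2.1(c) applies.

Let $p$ be odd. We use the following facts from [A, §§1.3, 5.1 and Theorem 2(4)]. With $N=2^{m+1}$, the spinor bundle $S$ satisfies $S^\vee\cong S(1)$, and its matrix factorization gives exact sequences
$$0\to\mathcal O_{\mathbb P^{n+1}}(-2)^N\to\mathcal O_{\mathbb P^{n+1}}(-1)^N\to S\to0,$$
$$0\to S(-1)\to\mathcal O_{Q_n}(-1)^N\to S\to0.$$
The bundles with no intermediate cohomology in any twist are exactly the direct sums of bundles $\mathcal O(t)$ and $S(t)$. This class is stable under $F_*$. Finally, $S(t)$ is a summand of $F_*(S(a))$ only if
$$(\tfrac n2-1)(p-1)\le a-tp\le\tfrac n2(p-1).\tag{3}$$

Put $\Sigma=S(-m)$. By (3), $\Sigma(u)$ is a summand of $F_*(\Sigma(a))$ only if $|a-pu|\le(p-1)/2$. In that case
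$$u=0\ \text{ if }a=0,\qquad |u|<|a|\ \text{ if }a\ne0.\tag{4}$$

The first exact sequence shows that $S^\vee(-j)=S(1-j)$ is acyclic for $1\le j\le n$. The second then gives
$$\operatorname{Ext}^i(S,S)\cong H^{i+n}(S^\vee\otimes S(-n))=0\qquad(i>0).$$

Fix $0<i<n$. Call a pair $(E,E')$ *good* if $\operatorname{Ext}^i(E,E')\to\mathsf h^i(E,E')$ is zero. This map factors through $\operatorname{Ext}^i(F_*E,F_*E')$. So a pair is good if every pair formed from an indecomposable summand of $F_*E$ and one of $F_*E'$ is good.

Among pairs of line bundles and twisted spinor bundles, those containing a line bundle are good because their $\operatorname{Ext}^i$ vanishes. The same holds for $(\Sigma,\Sigma)$. By (4) and induction on $\max(|a|,|b|)$, every pair $(\Sigma(a),\Sigma(b))$ is good. Hence $(F^r_*\mathcal O,F^r_*\mathcal O)$ is good for all $r$, and $H^i(Q_n,\mathcal D)=0$.

It remains to treat $i=n$. Let $E=F^r_*\mathcal O$. Since $h^0(E)=1$, all its summands $\mathcal O(t)$ and $S(t)$ have $t\le0$. So $E$ embeds in a trivial bundle, and
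$$\operatorname{Ext}^n(E,E)^*=\operatorname{Hom}(E,E\otimes\omega)\subset\operatorname{Hom}(E,\omega)^\oplus=0,$$
because $H^n(E)=0$. Thus $H^n(Q_n,\mathcal D)=0$. ∎

## 5. The adjoint variety of $G_2$

For $p\ge11$, Kaneda [Ka] decomposed $F_*\mathcal O_K$ and showed that it has a nonzero self-extension. We prove that $K$ is nevertheless D-affine for every $p$.

The five bundles used below occur in Kaneda's decomposition. They are mutations of members of Kuznetsov's exceptional collection in characteristic zero [Ku]. We prove the properties we need directly, since small primes must be included.

### 5.1. A criterion

**Lemma 5.1.** *Let $X$ be a flag variety and $\mathcal B=F_*\mathcal O/\mathcal O$. Let $\mathcal T$ be a class of vector bundles stable under finite direct sums, $F_*$ and $\dagger$. Suppose that:*

(i) *$H^{>0}(E)=0$ and $\operatorname{Ext}^{>0}(E,E')=0$ for all $E,E'\in\mathcal T$;*

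(ii) *$F_*\mathcal B$ is a subbundle of a member of $\mathcal T$.*

*Then $X$ is D-affine.*

*Proof.* Let $\mathcal C$ be an $F_*$-stable class of bundles such that $H^{>0}(C)=0$ and $\mathsf h^{>0}(E,C)=0$ for all $C\in\mathcal C$ and $E\in\mathcal T$. We claim that $H^{>0}(C\otimes M)=0$ for all $C\in\mathcal C$ and all D-modules $M$.

Otherwise, let $d>0$ be the largest degree in which one of these groups is nonzero. The functors $H^d(C\otimes-)$ are then right exact on D-modules. Every D-module is a quotient of a free one, so $\mathsf h^d(\mathcal O,C)\neq0$ for some $C\in\mathcal C$.

Frobenius splitting gives $F^r_*\mathcal O=\mathcal O\oplus\mathcal B_r$, where $\mathcal B_r=\bigoplus_{0\le j<r}F^j_*\mathcal B$. By (ii), $F_*\mathcal B_r$ is a subbundle of some $E\in\mathcal T$. So $\mathcal D\otimes E^\vee$ surjects onto $\mathcal D\otimes(F_*\mathcal B_r)^\vee$. By right exactness,
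$$\mathsf h^d(\mathcal B_r,F^r_*C)=\mathsf h^d(F_*\mathcal B_r,F^{r+1}_*C)$$
is a quotient of $\mathsf h^d(E,F^{r+1}_*C)=0$. Also $\operatorname{Ext}^d(\mathcal O,F^r_*C)=0$. Thus $\operatorname{Ext}^d(F^r_*\mathcal O,F^r_*C)$ maps to zero in $\mathsf h^d(\mathcal O,C)$ for every $r$. This contradiction proves the claim.

By (i), the claim applies to $\mathcal C=\mathcal T$. Taking $M=\mathcal D\otimes(C^\dagger)^\vee$ and using (2), we get $\mathsf h^{>0}(E,C)=0$ for every $E\in\mathcal T$ and every vector bundle $C$. So the claim also applies to $\mathcal C=\{F^r_*\mathcal O:r\geq0\}$, and $X$ is D-affine. ∎

### 5.2. Bundles on $K$

Let $G$ have type $G_2$, and put $Z=G/B$. Write weights in the basis of fundamental weights, so that the simple roots are $\alpha_1=(2,-1)$ and $\alpha_2=(-3,2)$. The roots are
$$\text{short: }\pm(1,0),\ \pm(1,-1),\ \pm(2,-1);\qquad\text{long: }\pm(0,1),\ \pm(3,-1),\ \pm(3,-2).$$
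Let $L(a,b)$ be the corresponding line bundle on $Z$, globally generated for $a,b\geq0$. There are two $\mathbb P^1$-bundles, $\pi:Z\to K$ and $\sigma:Z\to Q_5$. They satisfy
$$\pi^*\mathcal O(1)=L(0,1),\quad\sigma^*\mathcal O(1)=L(1,0),\quad\omega_\pi=L(-2,1),\quad\omega_\sigma=L(3,-2).$$
We also have $\omega_K=\mathcal O(-3)$.

Put $\mathcal U=\pi_*L(1,0)$. It has rank two and determinant $\mathcal O(1)$, so $\mathcal U^\vee=\mathcal U(-1)$. Write $\mathcal U_a=\operatorname{Sym}^a\mathcal U$, with $\mathcal U_{-1}=0$. Cohomology along the two $\mathbb P^1$-bundles gives
$$\begin{gathered}R\pi_*L(a,b)=\mathcal U_a(b)\quad(a\geq-1),\\ R\pi_*L(-2,b)=\mathcal O(b-1)[-1],\qquad R\pi_*L(-3,b)=\mathcal U(b-2)[-1],\end{gathered}\tag{5}$$
$$H^*(L(a,-1))=0,\qquad H^i(L(a,-2))=H^{i-1}(L(a-3,0)).\tag{6}$$
With Kempf vanishing, these show that $\mathcal U_a(b)$ has no higher cohomology for $b\geq-1$.

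In every characteristic, $\mathcal U_a\otimes\mathcal U_{a'}$ has a filtration with quotients $\mathcal U_{a+a'-2j}(j)$, for $0\le j\le\min(a,a')$. By (5) and (6), the bundles $\mathcal U_a(-1)$, $\mathcal U(-2)$ and $\mathcal U_2(-2)$ are acyclic. Using Serre duality, we conclude that $R\operatorname{Hom}(\mathcal U,\mathcal U)=k$ and that the following bundles are acyclic:
$$\mathcal O(-1),\ \mathcal O(-2),\quad\mathcal U(-1),\ \mathcal U(-2),\ \mathcal U(-3),\quad\mathcal U\otimes\mathcal U(-2),\ \mathcal U\otimes\mathcal U(-3).\tag{7}$$

Let $V=H^0(\mathcal U)$, which has dimension seven, and let $A=\ker(V\otimes\mathcal O\to\mathcal U)$. The weights of $V$ are zero and the short roots. Filtering by the coefficient of $\alpha_2$ gives an equivariant exact sequence
$$0\to\mathcal U(-1)\to A\to\mathcal U_2(-1)\to0.\tag{8}$$
The last term is a symmetric square also when $p=2$, because the restriction of the induced module $V$ to a Levi subgroup has a good filtration [J, II.4.24].

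Let $\mathcal T$ be the class of finite direct sums of the bundles
$$\mathcal O(-2),\quad A^\vee(-2),\quad\mathcal U(-2),\quad A(-1),\quad\mathcal O(-1).\tag{9}$$
The duality $\dagger$ reverses this list. By (7), all its members are acyclic.

**Lemma 5.2.** *We have $\operatorname{Ext}^{>0}(E,E')=0$ for $E,E'\in\mathcal T$.*

*Proof.* By (7), the sequence $\mathcal U(-3),\mathcal O(-2),\mathcal U(-2),\mathcal O(-1),\mathcal U(-1)$ is exceptional. Mutating its first pair and its last pair gives (9), so (9) is exceptional.

It remains to consider $E$ preceding $E'$ in (9). Up to the symmetry $\dagger$, the bundle $E^\vee\otimes E'$ is one of
$$A^\vee,\quad\mathcal U,\quad A(1),\quad\mathcal O(1),\quad A\otimes\mathcal U,\quad A\otimes A(1).$$
The first is the quotient of $V^*\otimes\mathcal O$ by the acyclic bundle $\mathcal U(-1)$. By (8), the others are filtered by bundles $\mathcal U_a(b)$ with $b\ge-1$. So none has higher cohomology. ∎

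**Lemma 5.3.** *Let $N$ be a vector bundle such that $N\otimes E$ is acyclic for $E=\mathcal O(-1),\mathcal O,\mathcal O(1),\mathcal U(-1),\mathcal U$. Then $N\cong\mathcal U(-2)^\oplus$.*

*Proof.* Let $\mathcal N$ be the cone of the evaluation map $R\operatorname{Hom}(\mathcal U(-2),N)\otimes\mathcal U(-2)\to N$. It suffices to show that $\mathcal N=0$. Put
$$\Lambda=\{\lambda:R\Gamma(Z,\pi^*\mathcal N\otimes L(\lambda))=0\}.$$
By (7) and the construction of $\mathcal N$, this set contains $(0,b)$ and $(1,b)$ for $b=-1,0,1$. By (5), it contains every $(-1,b)$. It also contains $(-2,b+1)$ whenever it contains $(0,b)$, and $(-3,b+2)$ whenever it contains $(1,b)$.

For $M=V$ or $M=\mathfrak g$, the bundle $M\otimes L(\lambda)$ is filtered by the $L(\lambda+\gamma)$, where $\gamma$ runs through the weights of $M$. The nonzero weights have multiplicity one. So if $\Lambda$ contains $\lambda$ and all but one of the $\lambda+\gamma$, it contains the remaining one. Apply this rule in the following order.

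| Step | $M$ | $\lambda$ | New element of $\Lambda$ |
|---|---|---|---|
| 1 | $V$ | $(0,0)$ | $(2,-1)$ |
| 2 | $V$ | $(0,1)$ | $(2,0)$ |
| 3 | $V$ | $(1,0)$ | $(3,-1)$ |
| 4 | $\mathfrak g$ | $(0,0)$ | $(3,-2)$ |
| 5 | $V$ | $(1,-1)$ | $(2,-2)$ |
| 6 | $V$ | $(0,-1)$ | $(1,-2)$, hence also $(-3,0)$ |
| 7 | $V$ | $(2,-1)$ | $(4,-2)$ |
| 8 | $\mathfrak g$ | $(1,-1)$ | $(4,-3)$ |
| 9 | $V$ | $(2,-2)$ | $(3,-3)$ |
| 10 | $\mathfrak g$ | $(0,-1)$ | $(0,-2)$ |

Now $\Lambda$ contains $(0,b)$ and $(1,b)$ for $b=-2,-1,0$. We can therefore repeat the argument with $\mathcal N(-1)$. By induction, $R\Gamma(\mathcal N(-j))=0$ for all $j\geq0$. Serre duality and the ampleness of $\mathcal O(1)$ give $\mathcal N=0$. ∎

### 5.3. Stability under Frobenius

**Lemma 5.4.** *Let $N$ be an acyclic vector bundle. Suppose that both $E=N$ and $E=N^\dagger$ satisfy:*

(a) *$E$ is the kernel of a map $\mathcal O(-1)^\oplus\to\mathcal U(-1)^\oplus$;*

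(b) *$H^i(E(1))=0$ for $i\ge1$;*

(c) *$H^i(E\otimes\mathcal U)=0$ for $i\geq2$.*

*Then $N\in\mathcal T$.*

*Proof.* By (a), there is an exact sequence $0\to E(1)\to\mathcal O^\oplus\to C\to0$ with $C\subset\mathcal U^\oplus$. By (b), it is exact on global sections. Hence $E(1)$ is the direct sum of a trivial bundle and the kernel of the evaluation map $H^0(C)\otimes\mathcal O\to C$.

Since $\operatorname{End}\mathcal U=k$ and $C\subset\mathcal U^\oplus$, every nonzero map $\mathcal U\to C$ splits. So $C=\mathcal U^\oplus\oplus C'$ with $\operatorname{Hom}(\mathcal U,C')=0$. Accordingly,
$$E=\mathcal O(-1)^\oplus\oplus A(-1)^\oplus\oplus E',\qquad E'(1)=\ker(H^0(C')\otimes\mathcal O\to C').$$
We have $H^0(E'(1))=0$. As $R\operatorname{Hom}(\mathcal U,\mathcal O)=0$, we also have
$$H^0(E'\otimes\mathcal U)=0,\qquad H^1(E'\otimes\mathcal U)=\operatorname{Ext}^1(\mathcal U,E'(1))=\operatorname{Hom}(\mathcal U,C')=0.$$
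By (b) and (c), both $E'(1)$ and $E'\otimes\mathcal U$ are acyclic.

Let $N'$ be an indecomposable summand of $N$ other than $\mathcal O(-1)$, $A(-1)$, $\mathcal O(-2)$ and $A^\vee(-2)$. By Krull–Schmidt, the case $E=N$ shows that $N'(1)$ and $N'\otimes\mathcal U$ are acyclic. The case $E=N^\dagger$ and Serre duality show that $N'(-1)$ and $N'\otimes\mathcal U(-1)$ are acyclic. Since $N'$ itself is acyclic, Lemma 5.3 gives $N'\cong\mathcal U(-2)$. ∎

For $q=p^r$, the bundle $F^r_*L(q-1,q-1)$ is trivial (Andersen, Haboush; see [J, II.3.18–3.19]). The projection formula and (5) give
$$F^r_*(\mathcal U_{q-1}(-1))=\mathcal O(-1)^\oplus,\qquad F^r_*(\mathcal U_{2q-1}(-1))=\mathcal U(-1)^\oplus.\tag{10}$$

**Proposition 5.5.** *If $p\neq3$, then $F_*\mathcal T\subset\mathcal T$.*

*Proof.* First let $E$ be one of $\mathcal O(-1)$, $\mathcal O(-2)$, $\mathcal U(-2)$. These bundles are acyclic and are permuted by $\dagger$. So it suffices to check conditions (a)–(c) of Lemma 5.4 for each $F_*E$.

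*Condition (a).* We first show that $E(1)$ is the kernel of a map $\mathcal O^\oplus\to\mathcal U^\oplus$. This is trivial for $E(1)=\mathcal O$.

Realize $G$ as the automorphism group of the split octonions $\mathbb O$, with the usual Zorn basis $e_1,e_2,u_1,u_2,u_3,v_1,v_2,v_3$. Then $\mathcal U^\vee$ is the equivariant subbundle of $\mathbb O\otimes\mathcal O$ whose fibre at a suitable point is $\langle u_1,v_2\rangle$. In every characteristic,
$$\{x:xu_1=0\}=\langle e_2,u_1,v_2,v_3\rangle,\qquad\{x:xv_2=0\}=\langle e_1,u_1,u_3,v_2\rangle.$$
These spaces intersect in $\langle u_1,v_2\rangle$. Octonion multiplication and exterior multiplication therefore give, respectively,
$$\mathcal U(-1)=\ker(\mathbb O\otimes\mathcal O\to\mathbb O\otimes\mathcal U),\qquad\mathcal O(-1)=\ker(\Lambda^2\mathbb O\otimes\mathcal O\to\Lambda^3\mathbb O\otimes\mathcal U).$$

Put $L=L(1,0)$. In all three cases we now have $E(1)=\pi_*\mathcal G$, where $\mathcal G$ is the kernel of a map $\phi:\mathcal O_Z^a\to L^{\oplus}$. Choose sections $t_i$ generating $L^{p-1}$. The map $g\mapsto(t_ig)_i$ identifies $\mathcal G$ with the sheaf of tuples $(g_i)$, with $g_i\in(L^{p-1})^{\oplus a}$, satisfying
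$$t_ig_j=t_jg_i,\qquad\phi(g_i)=0.$$
These equations take values in sums of copies of $L^{2p-2}$ and $L^p$, both of which embed in $(L^{2p-1})^\oplus$. So $\mathcal G$ is the kernel of a map $(L^{p-1})^\oplus\to(L^{2p-1})^\oplus$. Applying $\pi_*$ and twisting gives an exact sequence
$$0\to E\to\mathcal U_{p-1}(-1)^\oplus\to\mathcal U_{2p-1}(-1)^\oplus.$$
Now apply $F_*$ and use (10).

*Condition (b).* We have $H^i((F_*E)(1))=H^i(E(p))=0$ for $i>0$, by Kempf vanishing.

*Condition (c).* We have $H^i(F_*E\otimes\mathcal U)=H^i(E\otimes F^*\mathcal U)$. Write $E=\mathcal U_j(b)$, with $(j,b)=(0,-1)$, $(0,-2)$ or $(1,-2)$. The standard structure of the $GL_2$-module $\operatorname{Sym}^{p+j}$, for $0\le j\le p-1$, gives
$$0\to E\otimes F^*\mathcal U\to\mathcal U_{p+j}(b)\to\mathcal U_{p-2-j}(b+j+1)\to0.$$
By (6), the middle term has no cohomology above degree one. The last term has no higher cohomology, since $b+j+1\geq-1$. This proves (c), and so $F_*E\in\mathcal T$.

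It remains to treat $A(-1)$, because $A^\vee(-2)=A(-1)^\dagger$. We split it off using the Casimir operator, as in [BB]. Let $\nu(a,b)=a^2+3ab+3b^2$ be the invariant quadratic form on weights. In a Chevalley basis, the element
$$\Omega=\nu(h_1+1,h_2+1)+\sum_{\alpha>0}\nu(\alpha)f_\alpha e_\alpha$$
is central in $U(\mathfrak g_{\mathbb Z})$. It acts on the sheaf $L(a,b)$, and hence on $\mathcal U_a(b)$, by the scalar $\nu(a+1,b+1)$. This holds over $\mathbb Q$, hence over $\mathbb Z$ and over $k$.

The action of $\mathfrak g$ on an equivariant bundle commutes with multiplication by $p$-th powers of functions. So $\Omega$ acts $\mathcal O$-linearly on the exact sequence
$$0\to F_*(A(-1))\to F_*(V\otimes\mathcal O(-1))\to F_*(\mathcal U(-1))\to0.$$
On the last term it acts by $\nu(2,0)=4$. By (8), the first term is killed by $(\Omega-1)(\Omega-3)$, since $\nu(2,-1)=1$ and $\nu(3,-1)=3$. For $p\ne3$, the scalar $4$ differs from both $1$ and $3$, so the sequence splits. Its middle term lies in $\mathcal T$, and hence so does $F_*(A(-1))$. ∎

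### 5.4. D-affinity of $K$

**Proposition 5.6.** *The variety $K$ is D-affine for every $p$.*

*Proof.* For $p=3$, the special isogeny of $G_2$ interchanges long and short roots. It induces a finite purely inseparable map $K\to Q_5$. Apply Lemma 2.1(c) and Proposition 4.1.

Let $p\ne3$. By Lemma 5.2 and Proposition 5.5, only condition (ii) of Lemma 5.1 remains to be checked. Differentiation along the fibres of $\sigma$ defines an operator
$$\delta:\mathcal O_K\to\pi_*\omega_\sigma=\mathcal U_3(-2),\qquad f\mapsto d_\sigma(\pi^*f).$$
We claim that its kernel is $\mathcal O_K^p$.

The tangent directions to the images of the fibres of $\sigma$ span an equivariant subbundle $\mathcal H\subset T_K$. Its fibre in $\mathfrak g/\mathfrak p$ contains $\mathfrak g_{-\alpha_2}$. Applying the root subgroup of $-\alpha_1$ shows that it contains $\mathfrak g_{-\alpha_2-j\alpha_1}$ for $0\le j\le3$. The remaining root space of $\mathfrak g/\mathfrak p$ is $[\mathfrak g_{-\alpha_2},\mathfrak g_{-\alpha_2-3\alpha_1}]$. All the structure constants used here are $\pm1$, so $\mathcal H+[\mathcal H,\mathcal H]=T_K$ in every characteristic. A function killed by $\delta$ is killed by $\mathcal H$, hence by $T_K$, and so is a $p$-th power. This proves the claim.

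Thus $\delta$ embeds $\mathcal B$ in $F_*(\mathcal U_3(-2))$. The cokernel is locally free by homogeneity. Since $p^2\geq4$, multiplication by generating sections gives inclusions of subbundles
$$\mathcal U_3(-2)\subset\mathcal U_3(-1)^\oplus\subset\mathcal U_{p^2-1}(-1)^\oplus.$$
By (10), $F_*\mathcal B$ is a subbundle of $\mathcal O(-1)^\oplus\in\mathcal T$. Lemma 5.1 now applies. ∎

## 6. Full flag varieties

For a simple reflection $s$, let $P_s=B\cup BsB$.

**Proposition 6.1.** *If $G/P_s$ is D-affine for every simple reflection $s$, then $Z=G/B$ is D-affine.*

*Proof.* Let $n=\dim Z$. For $w\in W$, let $O_w\subset Z\times Z$ be the $G$-orbit of $(B,wB)$. It has codimension $c_w=n-\ell(w)$. We prove by descending induction on $\ell(w)$ that
$$H^i_{O_w}(Z\times Z,\mathcal O\boxtimes\omega_Z)=0\qquad(i>c_w).\tag{11}$$
For $w=w_0$ this holds because the open orbit $G/T$ is affine.

Otherwise, choose $s$ with $sw>w$ and put $Y=G/P_s$. The union $O_w\cup O_{sw}$ is the preimage of a $G$-orbit $O'\subset Y\times Z$ under the $\mathbb P^1$-bundle $Z\times Z\to Y\times Z$. By the projection formula,
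$$H^i_{O_w\cup O_{sw}}(Z\times Z,\mathcal O\boxtimes\omega_Z)=H^i_{O'}(Y\times Z,\mathcal O\boxtimes\omega_Z).\tag{12}$$

Let $\mathcal R^j$ be the quasi-coherent sheaf on $Y$ whose sections over an affine open set $Y_0$ are $H^j_{O'\cap(Y_0\times Z)}(Y_0\times Z,\mathcal O\boxtimes\omega_Z)$. Differential operators on the first factor act on $\mathcal O\boxtimes\omega_Z$, and hence on its cohomology with supports. So $\mathcal R^j$ is a D-module on $Y$. Since $Y$ is D-affine, the Leray spectral sequence identifies (12) with $H^0(Y,\mathcal R^i)$.

A section of $G\to Y$ over a small affine open set $Y_0$ gives an automorphism of $Y_0\times Z$ that carries $O'$ to $Y_0\times(C_w\cup C_{sw})$. These two cells have codimensions $c_w$ and $c_w-1$. By (1), $\mathcal R^i=0$ for $i>c_w$. So (12) vanishes in those degrees.

The orbit $O_w$ is closed in $O_w\cup O_{sw}$. With coefficients in $\mathcal O\boxtimes\omega_Z$, we obtain an exact sequence
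$$H^{i-1}_{O_{sw}}\to H^i_{O_w}\to H^i_{O_w\cup O_{sw}}.$$
For $i>c_w$, the first term vanishes by induction, and we have just shown that the last vanishes. This proves (11).

The orbit $O_e$ is the diagonal $\Delta$. The sheaves $\mathcal H^j_\Delta(\mathcal O\boxtimes\omega_Z)$ vanish for $j\ne n$. Duality for the first projection, applied to the infinitesimal neighbourhoods of $\Delta$, gives the standard identification $\mathcal H^n_\Delta(\mathcal O\boxtimes\omega_Z)\cong\mathcal D_Z$. Hence
$$H^i(Z,\mathcal D_Z)=H^{n+i}_\Delta(Z\times Z,\mathcal O\boxtimes\omega_Z)=0\qquad(i>0).\qquad∎$$

**Proof of the theorem.** Necessity was proved in §3. Projective spaces are D-affine by [H], odd quadrics by Proposition 4.1, and $K$ by Proposition 5.6. In types $A_2$, $B_2$ and $G_2$, the two varieties $G/P_s$ are respectively
$$(\mathbb P^2,\mathbb P^2),\qquad(\mathbb P^3,Q_3),\qquad(Q_5,K).$$
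By Proposition 6.1, the three full flag varieties of rank two are D-affine. Products are covered by §2. ∎
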